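\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\thmref}[1]{Theorem~\ref{#1}}
\newcommand{\lemref}[1]{Lemma~\ref{#1}}
\newcommand{\propref}[1]{Proposition~\ref{#1}}
\newcommand{\corref}[1]{Corollary~\ref{#1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Ad}{\operatorname{Ad}}

\title{Cartan subalgebras in the W$^*$-algebra of Thompson's group $V$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cartan subalgebras, Group factors, Thompson's groups, Topological full groups.}
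\subjclass{Primary 46L10; Secondary 37A20, 20E32.}

\begin{document}

\begin{abstract}
We prove that the W*-algebra of Thompson's finitely presented simple group $V$ has a Cartan subalgebra. It is in fact isomorphic to the group measure space algebra of a free ergodic action of $V$ itself, and it has continuum many Cartan subalgebras up to unitary conjugacy. The existence result holds for the topological full group of every irreducible shift of finite type. We deduce that a finitely generated group can have a Cartan subalgebra in its W*-algebra while having no infinite amenable commensurated subgroup.
\end{abstract}

\maketitle

\section*{Introduction}

A W*-algebra with separable predual which contains a Cartan subalgebra is the algebra of a twisted countable equivalence relation. This is the theorem of Feldman and Moore \cite{fm}, of which J.~Renault \cite{ren} has recently given a proof based on Boolean inverse semigroups. It leaves one with the problem of deciding which algebras contain such a subalgebra. For the factor $W^*(\Gamma)$ of an icc group, one would like to read the answer on the group. The classical examples, which go back to Dixmier \cite{dix}, are the subalgebras $W^*(\Lambda)$, where $\Lambda$ is an abelian normal subgroup and every element outside $\Lambda$ has infinitely many conjugates under $\Lambda$. Connes' theorem \cite{con} adds further examples, such as amenable groups and wreath products with an amenable base. In every example of which I am aware, $\Gamma$ has an infinite amenable normal subgroup. In the opposite direction, Voiculescu \cite{voi} showed that the free group factors have no Cartan subalgebra. His result was later extended to hyperbolic groups, to free products and to many other groups (see \cite{op, cs, pv, ioa:afp} and the survey \cite{ioa:icm}). Together, these two lines of work suggest that $W^*(\Gamma)$ should have no Cartan subalgebra when the amenable radical of $\Gamma$ is trivial.

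We show that this fails for Thompson's group $V$. This group is finitely presented, simple and non-amenable \cite{cfp}. It is even C*-simple \cite{lm} and not inner amenable \cite{ho}. Nevertheless (\thmref{main}), there is a free ergodic measure preserving action of $V$ on a probability space $(X,\mu)$ such that
\[W^*(V)\simeq L^\infty(X,\mu)\rtimes V.\]
The Feldman--Moore relation is explicit (\propref{concrete}): its points are binary trees labelled by independent signs, and two trees are equivalent when they are isomorphic outside finite subtrees. The twist is trivial. The theorem applies as well to the Higman--Thompson groups $V_{d,r}$ and, more generally, to the topological full group of the Boolean groupoid of any irreducible shift of finite type (\corref{sft}). The Cartan subalgebra of $W^*(V)$ is far from unique (\thmref{many}), so that the above action has continuum many Cartan subalgebras in its crossed product.

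The group $V$ does have an infinite amenable subgroup which is commensurated, namely the group $H$ of finitary automorphisms of the binary tree (cf.\ \cite{cdm}), and our Cartan subalgebra lies in $W^*(H)$. One might therefore hope to save the above principle by replacing normal subgroups by commensurated ones. This fails too. Starting from $V$, we construct a finitely generated icc group which has no infinite amenable commensurated subgroup and whose factor has a Cartan subalgebra (\thmref{nocomm}).

The proof rests on the following observation. The algebra $W^*(V)$ contains two commuting copies of itself, which are exchanged by an involution $\sigma\in V$. There is an abelian subalgebra $B$ which is generated by $\sigma$ and by the symmetric elements of $B\otimes B$. As soon as $B$ is diffuse, a Hadamard matrix exchanges $\sigma$ with an antisymmetric sign in $B\otimes B$. Hence $B$ is unitarily conjugate to $B\otimes B$. Inserting this unitary at every node of a tree diagram produces a second copy of $V$, which normalizes $B$. The device of inserting a unitary at every node is borrowed from Cuntz's endomorphisms of $\mathcal O_n$ \cite{cun} and from Jones' construction of representations of Thompson's groups \cite{jon}. The recursive definition of $B$ is reminiscent of the Gelfand--Tsetlin algebra of the symmetric groups \cite{ov}.
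\vskip2mm
The paper has four sections. The first defines the groups and the representations that we use. The second constructs the Cartan subalgebra and gives its concrete realization. The third deals with non-uniqueness and the fourth with commensurated subgroups.
\vskip2mm
Elements of a group are identified with the canonical unitaries of its W*-algebra, whose trace is denoted by $\tau$. The trace preserving conditional expectation onto a subalgebra $B$ is written $E_B$. Since all our algebras are finite, a Cartan subalgebra is simply a maximal abelian subalgebra whose unitary normalizer generates the algebra.

\section{Full groups of graphs}

\subsection{The groups}
We fix a countable directed graph in which every vertex emits finitely many edges, and we make the following assumption.
\begin{center}
\it Every vertex emits two edges which have the same terminal vertex.
\end{center}
One such pair of edges is chosen at each vertex. We also fix a non-empty finite list of vertices, possibly with repetitions, called the {\it roots}. A {\it node} is a finite path starting from one of the roots, the different entries of the list being regarded as distinct. The {\it type} of a node $v$ is its terminal vertex, and its {\it children} are the nodes obtained by adding one edge to $v$. The infinite paths starting from the roots form a Cantor space $\Omega$. We write $[v]$ for the cylinder of the paths which begin with $v$. Two nodes are {\it incomparable} if their cylinders are disjoint.

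A {\it cut} is a finite set of nodes whose cylinders partition $\Omega$. To {\it expand} a cut at one of its nodes is to replace this node by its children. Every cut is obtained from the cut of the roots by finitely many expansions. Two cuts have a common expansion, which can be chosen to contain any node that they share. Every finite set of pairwise incomparable nodes is contained in a cut.

When $v$ and $v'$ have the same type, $\theta_{v',v}:[v]\to[v']$ is the homeomorphism $v\omega\mapsto v'\omega$. We say that a homeomorphism $g$ of $\Omega$ is {\it rigid at} $v$ if it agrees on $[v]$ with some $\theta_{v',v}$, and we then write $gv=v'$.

\begin{defn}
The {\it full group} $\Gamma$ is the group of homeomorphisms of $\Omega$ which are rigid at every node of some cut.
\end{defn}

This countable group is the group of units of the ample inverse semigroup of the groupoid of germs of the maps $\theta_{v',v}$. One vertex with $d\ge2$ loops and $r$ roots gives the Higman--Thompson group $V_{d,r}$, and $V=V_{2,1}$. If $g$ is rigid on a cut $\cC$, then $g\cC$ is a cut. We say that $g$ {\it preserves} $\cC$ if moreover $g\cC=\cC$. An element $g\ne1$ moves some point of $\Omega$. Therefore
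\begin{equation}\label{moved}
\text{$g$ is rigid at some node $v$ such that $v$ and $gv$ are incomparable.}
\end{equation}

The chosen pair of edges gives two children $v'$ and $v''$ of a node $v$, which have the same type. The {\it flip} $\sigma_v\in\Gamma$ exchanges $[v']$ and $[v'']$ by means of $\theta_{v'',v'}$ and its inverse, and is the identity elsewhere. We let $H$ be the subgroup generated by all the flips. With $g$ and $v$ as in \eqref{moved}, one has $\sigma_wg\sigma_w^{-1}=\sigma_w\sigma_{gw}g$ for every descendant $w$ of $v$, and these elements are distinct. Thus every group between $H$ and $\Gamma$ is icc.

\subsection{Homogeneous families}
Let $M=W^*(\Gamma)$. Given a node $v$, let $\Gamma_v$ be the subgroup of the elements supported in $[v]$ and let $M_v=W^*(\Gamma_v)$. The algebras attached to pairwise incomparable nodes commute and generate their tensor product. When $v$ and $v'$ have the same type, $\theta_{v',v}$ induces a trace preserving isomorphism of $M_v$ onto $M_{v'}$, which we call the {\it transport}. If $g$ is rigid at $v$, the restriction of $\Ad g$ to $M_v$ is the transport from $v$ to $gv$.

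\begin{defn}
A family of elements $x_v\in M_v$, or of subalgebras of the $M_v$, is {\it homogeneous} if it is invariant under all the transports.
\end{defn}

For example, the family of flips is homogeneous. Let $(u_v)$ be a homogeneous family of unitaries. We attach a unitary $U_\cC$ to every cut by requiring that $U_\cC=1$ for the cut of the roots and that
\begin{equation}\label{expand}
U_{\cC'}=u_vU_\cC\qquad\text{when $\cC'$ is the expansion of $\cC$ at $v$.}
\end{equation}
The result does not depend on the order of the expansions, because the unitaries attached to incomparable nodes commute.

\begin{lem}\label{gauge}
Let $(u_v)$ be a homogeneous family of unitaries. The formula
\[\pi(g)=U_{g\cC}^*\,g\,U_\cC,\]
where $\cC$ is any cut on which $g$ is rigid, defines a homomorphism $\pi$ of $\Gamma$ into the unitary group of $M$.
\end{lem}

\begin{proof}
Expanding $\cC$ at $v$ expands $g\cC$ at $gv$. Since $u_{gv}^*gu_v=g$, the right hand side is unchanged. Hence it does not depend on $\cC$. Given $g$ and $h$, choose $\cC$ such that $h$ is rigid on $\cC$ and $g$ is rigid on $h\cC$. Then $\pi(g)\pi(h)=U_{gh\cC}^*gU_{h\cC}U_{h\cC}^*hU_\cC=\pi(gh)$.
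\end{proof}

\section{Construction of a Cartan pair}

\subsection{Abstract realization}
We define subalgebras $B_v^n$ and $D_v^n$ of $M_v$, simultaneously for all nodes, by induction on $n$. We start with $B_v^0=\C1$. The algebra $D_v^n$ is generated by the algebras $B_w^n$, where $w$ runs over the children of $v$. The algebra $B_v^{n+1}$ is generated by $\sigma_v$ and by the algebra $(D_v^n)^{\sigma_v}$ of the elements of $D_v^n$ which commute with $\sigma_v$.

By induction, these are homogeneous families of finite dimensional abelian subalgebras of $W^*(H)$, and they increase with $n$. We denote by $B_v$ and $D_v$ the weak closures of their unions. Thus $D_v$ is the tensor product of the algebras $B_w$ attached to the children of $v$. By homogeneity, $\Ad\sigma_v$ exchanges two factors of this tensor product and fixes the others. The same is true of $D_v^n$.

\begin{lem}\label{diffuse}
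The abelian algebra $B_v$ is diffuse, and it is generated by $\sigma_v$ and $D_v^{\sigma_v}$.
\end{lem}

\begin{proof}
The normal map $({\rm id}+\Ad\sigma_v)/2$ sends $D_v^n$ onto $(D_v^n)^{\sigma_v}$ and $D_v$ onto $D_v^{\sigma_v}$. This gives the second assertion. Let $m_n$ be the supremum of the traces of the minimal projections of the algebras $B_v^n$. A node has at least two children, so a minimal projection of $D_v^n$ has trace at most $m_n^2$. Hence a minimal projection $q$ of $(D_v^n)^{\sigma_v}$ has trace at most $2m_n^2$. The algebra $D_v$ lies in the W*-algebra of the subgroup which preserves the cylinder of each child of $v$, and $\sigma_v$ is not in this subgroup. Therefore $\tau(\sigma_vq)=0$. The minimal projections of $B_v^{n+1}$ are the $(1\pm\sigma_v)q/2$, and they have trace $\tau(q)/2$. Thus $m_1=1/2$ and $m_{n+1}\le m_n^2$, so that $m_n$ tends to $0$.
\end{proof}

\begin{lem}\label{hadamard}
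There are homogeneous families of self-adjoint unitaries $\zeta_v\in D_v$ and $u_v=(\sigma_v+\zeta_v)/\sqrt2$ such that $u_v$ commutes with $D_v^{\sigma_v}$ and
\[u_v\sigma_vu_v=\zeta_v,\qquad u_vB_vu_v=D_v.\]
\end{lem}

\begin{proof}
It suffices to treat one node of each type and to transport the result. By \lemref{diffuse}, we can identify the two factors of $D_v$ exchanged by $\sigma_v$ with $L^\infty([0,1])$, in such a way that $\Ad\sigma_v$ is the exchange of the two variables $s$ and $t$. Let $\zeta_v$ be the sign of $s-t$. It is a self-adjoint unitary which anticommutes with $\sigma_v$. It follows that $u_v^2=1$ and $u_v\sigma_vu_v=\zeta_v$. Both $\sigma_v$ and $\zeta_v$ commute with $D_v^{\sigma_v}$, hence so does $u_v$. Therefore $u_vB_vu_v$ is generated by $\zeta_v$ and $D_v^{\sigma_v}$. This algebra is $D_v$. Indeed, every element of $D_v$ is the sum of an element which commutes with $\sigma_v$ and of an element $y$ which anticommutes with it, and $y=\zeta_v(\zeta_vy)$ with $\zeta_vy\in D_v^{\sigma_v}$.
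\end{proof}

From now on, $U_\cC$ and $\pi$ are those defined by this family $(u_v)$. Note that $U_\cC\in W^*(H)$. Given a cut $\cC$, let $B_\cC=\bigotimes_{v\in\cC}B_v$, and let $B$ be the algebra attached in this way to the cut of the roots. By \eqref{expand} and \lemref{hadamard},
\begin{equation}\label{conj}
U_\cC BU_\cC^*=B_\cC\qquad\text{for every cut $\cC$.}
\end{equation}
We write $(B,\tau)=L^\infty(X,\mu)$, where $(X,\mu)$ is a standard probability space.

\begin{thm}\label{main}
There exist an essentially free ergodic measure preserving action of $\Gamma$ on $(X,\mu)$ and an isomorphism
\[\Phi:L^\infty(X,\mu)\rtimes\Gamma\to W^*(\Gamma)\]
which carries $L^\infty(X,\mu)$ onto $B$. For every subgroup $\Lambda$ of $\Gamma$ containing $H$, it carries $L^\infty(X,\mu)\rtimes\Lambda$ onto $W^*(\Lambda)$. In particular, $B$ is a Cartan subalgebra of $W^*(\Lambda)$, and its Feldman--Moore twist is trivial.
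\end{thm}

\begin{proof}
If $g$ is rigid on $\cC$, then $gB_\cC g^{-1}=B_{g\cC}$ by homogeneity. By \eqref{conj}, $\pi(g)$ normalizes $B$. Thus $\alpha_g=\Ad\pi(g)$ defines a measure preserving action of $\Gamma$ on $(X,\mu)$.

Let us show that this action is essentially free. For a node $v$, define $j_v:B_v\to B$ by $j_v(y)=U_\cC^*yU_\cC$, where $\cC$ is a cut containing $v$. This does not depend on $\cC$, because an expansion at another node multiplies $U_\cC$ on the left by a unitary which commutes with $M_v$. If $v$ and $v'$ are incomparable, they belong to a common cut, so $j_v(B_v)$ and $j_{v'}(B_{v'})$ are independent. If $g$ is rigid at $v$, the definition of $\pi$ gives
\begin{equation}\label{action}
\alpha_g(j_v(y))=j_{gv}(gyg^{-1})\qquad(y\in B_v).
\end{equation}
Let $g\ne1$ and choose $v$ as in \eqref{moved}. By \lemref{diffuse}, there is a self-adjoint $y\in B_v$ whose distribution has no atom. Put $f=j_v(y)$. By \eqref{action}, $f$ and $\alpha_g(f)$ are independent random variables with this distribution. Hence they differ almost everywhere, and the set of fixed points of $g$ is negligible. Moreover, the relation $\pi(g)f=\alpha_g(f)\pi(g)$ gives $(f-\alpha_g(f))E_B(\pi(g))=0$, so that $E_B(\pi(g))=0$.

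Since $E_B(\pi(g))=0$ for all $g\neq1$, the covariant representation formed by the inclusion of $B$ and by $\pi$ preserves the canonical trace of the algebraic crossed product. It therefore extends to an isomorphism $\Phi$ of $L^\infty(X,\mu)\rtimes\Gamma$ onto the W*-algebra generated by $B$ and $\pi(\Gamma)$.

It remains to identify the image. Let $N$ be the W*-algebra generated by $B$ and $\pi(H)$. We show by induction on the number of expansions that $U_\cC\in N$ for every cut $\cC$. Suppose that $U_\cC\in N$ and let $v\in\cC$. By \eqref{conj}, $N$ contains $B_\cC$, hence $\sigma_v$. The flip $\sigma_v$ preserves the expansion $\cC'$ of $\cC$ at $v$, so that
\[\pi(\sigma_v)=U_\cC^*u_v\sigma_vu_vU_\cC=U_\cC^*\zeta_vU_\cC.\]
Therefore $N$ contains $\zeta_v$. It then contains $u_v$ and $U_{\cC'}=u_vU_\cC$, which completes the induction.

Now let $H\subset\Lambda\subset\Gamma$. The formula $g=U_{g\cC}\pi(g)U_\cC^*$ shows that the W*-algebra generated by $B$ and $\pi(\Lambda)$ contains $\Lambda$. It is contained in $W^*(\Lambda)$, because $B$ and the $U_\cC$ lie in $W^*(H)$. Thus $\Phi(L^\infty(X,\mu)\rtimes\Lambda)=W^*(\Lambda)$. This is a factor, so the action of $\Lambda$ is ergodic. The last assertion holds for every essentially free action.
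\end{proof}

For shifts of finite type, the assumption made on the graph is only a matter of presentation.

\begin{cor}\label{sft}
Let $\Gamma$ be a Higman--Thompson group $V_{d,r}$ or, more generally, the topological full group of the groupoid of a one-sided shift of finite type given by an irreducible matrix which is not a permutation matrix. Then $W^*(\Gamma)$ is isomorphic to the crossed product by a free ergodic measure preserving action of $\Gamma$.
\end{cor}

\begin{proof}
The case of $V_{d,r}$ is contained in the theorem. Let $G_A$ be the groupoid associated with an irreducible matrix $A$ which is not a permutation matrix, and let $Y$ be a non-empty compact open set of units. According to \cite[Theorem 6.2]{mat}, the isomorphism class of the reduction of $G_A$ to $Y$ depends only on $\det(I-A)$ and on the pair formed by the group $F={\rm coker}(I-A^t)$ and the class of $Y$ in $F$. Here the class of a cylinder of type $i$ is the generator $x_i$ of $F$.

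Write $F=\bigoplus_{i=1}^n\Z/d_i\Z$ with $d_i\ge0$. Let $A'=I+J+{\rm diag}(0,d_1,\dots,d_n)$, where all the entries of $J$ are $1$. Subtracting the first row of $A'-I$ from the others, one sees that its cokernel is $F$ and that $\det(I-A')=(-1)^{n+1}d_1\cdots d_n$. After adding one more $d_i=1$ if necessary, we have $\det(I-A')=\det(I-A)$. The sum of the generators of the cokernel of $A'-I$ is $0$. Hence every element of $F$ is a combination of them with positive coefficients, and is the class of a non-empty union of disjoint cylinders. Thus $G_A$ is isomorphic to the reduction of $G_{A'}$ to such a union. The graph of $A'$ has at least two loops at each vertex. We apply \thmref{main} to this graph, taking the types of these cylinders as roots.
\end{proof}

\subsection{Concrete realization}
In the rest of the paper, $\Gamma=V$ and $M=W^*(V)$. The nodes are the finite words in the letters $0$ and $1$, and $H$ is the group of finitary automorphisms of the binary tree. We write $\iota_v:M\to M_v$ for the transport from the root to $v$, and we drop the index from $\sigma$, $u$ and $D$ at the root.

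A {\it signed tree} is an isomorphism class of rooted binary trees whose vertices carry signs. No order is given on the two children of a vertex. Two infinite signed trees are {\it almost isomorphic} if one can remove a finite rooted subtree from each of them so that the remaining signed forests are isomorphic.

\begin{prop}\label{concrete}
For $\Gamma=V$, one can take for $(X,\mu)$ the space of infinite signed trees, with the law given by independent uniform signs. On a conull set, the Feldman--Moore relation of $(W^*(V),B)$ is almost isomorphism.
\end{prop}

\begin{proof}
The proof of \lemref{diffuse} shows that a point of the spectrum of $B^{n+1}$ consists of a sign, which is the value of $\sigma$, and of an unordered pair of points of the spectrum of $B^n$. Under $\tau$, the sign is uniform and independent of the pair, which is obtained from two independent points. By induction, the spectrum of $B^n$ is the space of signed trees with $n$ levels, and the inclusion of $B^n$ into $B^{n+1}$ is dual to the deletion of the last level. This gives the first assertion.

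Let $x\mapsto x_v$ be the map from $X$ to $X$ which is dual to $j_v\circ\iota_v:B\to B$. The following properties hold on an invariant conull set. By \eqref{conj}, $x\mapsto(x_v)_{v\in\cC}$ is injective for every cut $\cC$. By \eqref{expand}, $x_{vi}=(x_v)_i$ for $i=0,1$. Since $u$ commutes with $D^\sigma$, the trees $x_0$ and $x_1$ are, in some order, those which hang from the root of $x$. Hence the families $(x_v)_{v\in\cC}$ are exactly the forests obtained by removing a finite rooted subtree from $x$. Finally, \eqref{action} says that $(gx)_{gv}=x_v$ when $g$ is rigid at $v$. Every bijection between two cuts comes from an element of $V$, so the orbits are the classes of almost isomorphism.
\end{proof}

\section{Non-uniqueness}

Factors with several Cartan subalgebras have been known since \cite{cj}; see also \cite{sv}. We obtain new Cartan subalgebras of $W^*(V)$ by moving $B$ along a one-parameter group of automorphisms. It is provided again by \lemref{gauge}. The first assertion of the next lemma could also be derived from the description of the characters of $V$ in \cite{dm}.

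\begin{lem}\label{endo}
Let $w$ be a unitary of $M$. Let $W_\cC$ and $\lambda$ be the unitaries and the homomorphism defined by the homogeneous family $(\iota_v(w))$. Then $\lambda$ extends to a trace preserving normal endomorphism of $M$, and
\begin{equation}\label{self}
\lambda(\iota_v(y))=W_\cC^*\,\iota_v(\lambda(y))\,W_\cC\qquad(y\in M,\ v\in\cC).
\end{equation}
\end{lem}

\begin{proof}
We have to show that $\tau(\lambda(g))=0$ for $g\ne1$. This is clear if $g$ preserves a cut, because $\lambda(g)$ is then unitarily conjugate to $g$. In general, choose $v$ as in \eqref{moved} and put $g_h=\iota_{gv}(h)g\iota_{gv}(h)^{-1}$ for $h\in H$. For $h\neq h'$, the element $g_h^{-1}g_{h'}$ is conjugate to $\iota_v(k)\iota_{gv}(k)^{-1}$, where $k=h^{-1}h'$. The latter is non-trivial and preserves a cut. Hence the $\lambda(g_h)$ form an infinite orthonormal family in $L^2(M)$. They all have the same trace as $\lambda(g)$, which must be $0$ by Bessel's inequality.

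It suffices to check \eqref{self} when $y=g$ belongs to $V$. If $g$ is rigid on $\cD$, then $\iota_v(g)$ is rigid on the cut $(\cC\setminus\{v\})\cup v\cD$. The unitary attached to this cut is $\iota_v(W_\cD)W_\cC$. The same holds with $g\cD$ in place of $\cD$, and \eqref{self} follows.
\end{proof}

Let $\kappa\in V$ be the involution which exchanges $[0100]$ and $[0110]$ by prefix replacement and is the identity elsewhere. Thus $\iota_v(\kappa)$ changes only the letter of rank $|v|+3$. It does so on the sequences which begin with $v$ and whose letters of rank $|v|+1$, $|v|+2$ and $|v|+4$ are $0$, $1$ and $0$. We put
\[K_j=\sum_{|v|=j}\iota_v(\kappa).\]
Given $t\in\R$, we denote by $W^t_\cC$ and $\lambda_t$ the unitaries and the endomorphism defined by $w=e^{it\kappa}$. The cut of all the words of length $n$ is denoted by $\cC(n)$.

\begin{lem}\label{flow}
The elements $K_j$ commute with each other and are fixed by every $\lambda_t$. The $\lambda_t$ form a one-parameter group of automorphisms of $M$.
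\end{lem}

\begin{proof}
Since $K_{i+j}=\sum_{|v|=i}\iota_v(K_j)$, the first assertion reduces to the commutation of $\kappa$ with $K_j$ for $j\geq1$. If $|v|=1$, the supports of $\kappa$ and $\iota_v(\kappa)$ are disjoint, as one sees on the second letter. If $|v|=2$, the same is seen on the fourth letter. For $j\ge3$, write $\iota_v(\kappa)=\iota_{v0}(\kappa')$, where $\kappa'$ exchanges $[100]$ and $[110]$. The element $\kappa$ preserves $\cC(j+1)$ and does not change the last letter of its nodes. Hence it permutes the terms of $K_j$.

It follows that
\begin{equation}\label{level}
W^t_{\cC(n)}=\exp\big(it(K_0+\dots+K_{n-1})\big).
\end{equation}
The terms of $K_j$ preserve $\cC(j+4)$, so $\lambda_t(K_j)$ is the conjugate of $K_j$ by such a unitary. Therefore $\lambda_t(K_j)=K_j$. In particular $\lambda_t(\kappa)=\kappa$, and \eqref{self} gives $\lambda_t(\iota_v(e^{is\kappa}))=(W^t_\cC)^*\iota_v(e^{is\kappa})W^t_\cC$ for $v\in\cC$. By induction on the number of expansions, $\lambda_t(W^s_\cC)=(W_\cC^t)^*W_\cC^{s+t}$. Substituting this in the definition of $\lambda_s(g)$, we obtain $\lambda_t(\lambda_s(g))=\lambda_{s+t}(g)$. Finally, $\lambda_0$ is the identity.
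\end{proof}

\begin{thm}\label{many}
The Cartan subalgebras $\lambda_t(B)$ of $W^*(V)$, $t\in\R$, fall into continuum many classes for unitary conjugacy.
\end{thm}

\begin{proof}
The set of those $t$ for which $\lambda_t(B)$ is unitarily conjugate to $B$ is a subgroup of $\R$, and its cosets index the classes. We show that it is countable. We use the easy half of Popa's intertwining criterion \cite{pop}.

Let $a_n=\prod_{|v|=n}\sigma_v$ be the element of $H$ which changes the letter of rank $n+1$. Since $a_0=\sigma$ and $a_{n+1}=\iota_0(a_n)\iota_1(a_n)$, it belongs to $B$. Put $y_t=\lambda_t(a_3)$. As $a_{n+3}=\prod_{|v|=n}\iota_v(a_3)$, formula \eqref{self} gives
\[W^t_{\cC(n)}\,\lambda_t(a_{n+3})\,(W^t_{\cC(n)})^*=\prod_{|v|=n}\iota_v(y_t).\]
The terms of $K_0,\dots,K_{n-1}$ involve only the first $n+3$ letters. Hence $a_{n+3}$ commutes with $W^t_{\cC(n)}$. This unitary is fixed by $\lambda_t$, so it also commutes with $\lambda_t(a_{n+3})$. Thus
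\begin{equation}\label{product}
\lambda_t(a_{n+3})=\prod_{|v|=n}\iota_v(y_t).
\end{equation}

By \eqref{level}, $y_t=e^{-itS}a_3e^{itS}$, where $S=K_0+\dots+K_3$. The Fourier coefficients of $y_t$ are entire functions of $t$, and the derivative of $y_t$ at $0$ is $i(a_3Sa_3-S)a_3$. The element $\kappa$ occurs once in $S$. It does not occur in $a_3Sa_3$: the support of $a_3\kappa a_3$ is disjoint from that of $\kappa$, and the other terms do not change the third letter. Therefore the coefficient of $y_t$ at $\kappa a_3$ is a non-zero entire function. Fix $t$ outside its countable set of zeros. Since $\kappa[010]$ is not a cylinder, $\kappa a_3\notin H$. Hence
\[c=\|E_{W^*(H)}(y_t)\|_2<1.\]

Let $g,g'\in V$. We claim that, for $n$ large enough, an element $\prod_{|v|=n}\iota_v(g_v)$ can belong to $gHg'$ only if all the $g_v$ belong to $H$. Choose $n$ so large that, for every $v$ of length $n$, $g'$ is rigid at $v$ and $g$ is rigid at all the nodes of length $|g'v|$. An element $h\in H$ acts on the cylinder of a node $w$ by $w\omega\mapsto w'h'(\omega)$, where $|w'|=|w|$ and $h'\in H$. Hence $ghg'$ acts on $[v]$ by $v\omega\mapsto v'h'(\omega)$ for some node $v'$ and some $h'\in H$. This proves the claim.

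By the claim and \eqref{product}, $\|E_{W^*(H)}(g^{-1}\lambda_t(a_{n+3})g'^{-1})\|_2\le c^{2^n}$ for $n$ large enough. By linearity and Kaplansky's density theorem, $\|E_{W^*(H)}(z^*\lambda_t(a_n)z)\|_2$ tends to $0$ for every $z\in M$. If we had $\lambda_t(B)=zBz^*$ with $z$ unitary, then $z^*\lambda_t(a_n)z$ would be a unitary of $B\subset W^*(H)$ and this norm would be $1$.
\end{proof}

\section{Commensurated subgroups}

A subgroup $C$ of a group $G$ is {\it commensurated} if $C\cap\gamma C\gamma^{-1}$ has finite index in $C$ for every $\gamma\in G$. We now construct a group with a Cartan subalgebra but no infinite amenable subgroup of this kind. We exploit a difference between subgroups and subalgebras. The former are discrete, whereas the latter can be rotated slowly along the coordinates of an infinite tensor product.

For every prime $p$, there is an element of $V$ of order $p$ which preserves a cut. Its conjugates also preserve cuts, since the nodes of an invariant cut can be expanded to any common depth. Finitely many of these conjugates generate $V$, because $V$ is simple and finitely generated. Listing these generators prime after prime, we obtain a sequence $(g_k)_{k\ge1}$ with the following properties:
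\begin{enumerate}
\item $g_k$ preserves a cut $\cC_k$ and has prime order $p_k$, and $p_k\to\infty$;
\item for every $k_0$, the elements $g_k$ with $k\ge k_0$ generate $V$.
\end{enumerate}

We work in the unrestricted wreath product $V^\Z\rtimes\Z$. Let $a$ be the shift, so that $(a\gamma a^{-1})_i=\gamma_{i-1}$. Let $b\in V^\Z$ be given by $b_i=g_k$ if $i=\pm4^k$ for some $k\geq 1$, and $b_i=1$ otherwise. We define $G$ as the group generated by $a$, $b$ and the copy of $V$ at the coordinate $0$. It is finitely generated and contains $N=\bigoplus_\Z V$ as a normal subgroup.

The subgroup $G_0=G\cap V^\Z$ is generated by $N$ and the elements $a^jba^{-j}$. The supports of two of these elements have finite intersection. Hence every $\gamma\in G_0$ agrees, outside finitely many coordinates, with a product of powers of distinct elements $a^jba^{-j}$. In particular, if $\gamma\in G_0\setminus N$, there are integers $j$ and $m\ne0$ such that
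\begin{equation}\label{tail}
\gamma_{4^k+j}=g_k^m\ne1\qquad\text{for all large $k$.}
\end{equation}

\begin{lem}\label{finite}
Every amenable commensurated subgroup $C$ of $G$ is finite.
\end{lem}

\begin{proof}
Given a subgroup $L$ of $V^\Z$, we write $L_i$ for its projection on the coordinate $i$.

We first show that $C\subset G_0$. Otherwise, let $c\in C$ have a non-zero image in $\Z$. For $x$ in the copy of $V$ at the coordinate $0$, there is $n\ge1$ such that $xc^nx^{-1}\in C$. Then $xc^nx^{-1}c^{-n}$ belongs to $C\cap N$, and its coordinate $0$ is $x$. Thus $(C\cap N)_0=V$, which contradicts amenability.

Next, we show that the commensurated subgroup $L=C\cap N$ is finite. The elements of $L$ have finite supports. Hence a subgroup of finite index of $L$ has the same projections as $L$ on all but finitely many coordinates. Applying this to $L\cap aLa^{-1}$, we get $L_i=L_{i-1}$ for $|i|$ large. Thus $L_i$ is equal to a fixed subgroup $L_+$ for $i$ large, and to a fixed subgroup $L_-$ for $-i$ large. Applying it to $L\cap bLb^{-1}$, we see that $g_k$ normalizes $L_+$ and $L_-$ for all large $k$. By (2), these are amenable normal subgroups of $V$, hence trivial. So $L$ is supported on a finite set of coordinates. Then $L\cap a^jLa^{-j}$ is trivial for $j$ large, and $L$ is finite.

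Let $x\in N$. For $c$ in the finite index subgroup $C\cap x^{-1}Cx$ of $C$, the commutator $xcx^{-1}c^{-1}$ lies in the finite group $L$. Therefore $x$ has finitely many conjugates under $C$. As $V$ is finitely generated and has trivial centre, it follows that each $C_i$ is finite. Let $J$ bound the indices of $C\cap aCa^{-1}$ in $C$ and in $aCa^{-1}$. The groups $C_i$ and $C_{i-1}$ have a common subgroup of index at most $J$ in both. Hence the primes larger than $J$ which divide $|C_i|$ do not depend on $i$. If $C$ contained an element outside $N$, then by \eqref{tail} $p_k$ would divide $|C_0|$ for all large $k$, which is absurd. Therefore $C=L$.
\end{proof}

\begin{thm}\label{nocomm}
The group $G$ is finitely generated and icc, it has no infinite amenable commensurated subgroup, and $W^*(G)$ has a Cartan subalgebra.
\end{thm}

\begin{proof}
In view of \lemref{finite}, we only have to construct the Cartan subalgebra and to check that $W^*(G)$ is a factor. We call $I_k=[4^k-k,4^k+k]$ the $k$-th window. We choose unitaries $z_i\in M$, with $z_{-i}=z_i$, such that
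\begin{equation}\label{slow}
z_i\in\C\,U_{\cC_k}\ \text{ for } i\in I_k,\qquad\qquad\sum_{i\in\Z}|1-\tau(z_iz_{i-1}^*)|<\infty.
\end{equation}
To do so, we take $z_i$ constant on each window and equal to $U_{\cC_1}$ for $|i|\le5$. There are $L_k=3\cdot4^k-2k-1\ge4^k$ steps from the end of $I_k$ to the beginning of $I_{k+1}$. Up to a scalar, $U_{\cC_{k+1}}U_{\cC_k}^*=\exp(\sqrt{-1}\,h_k)$, where $h_k$ is self-adjoint, $\tau(h_k)=0$ and $\|h_k\|\le2\pi$. At each of these steps, we put $z_i=\exp(\sqrt{-1}\,h_k/L_k)z_{i-1}$. Then $|1-\tau(z_iz_{i-1}^*)|\le2\pi^2/L_k^2$. The contribution of this gap to the series is at most $2\pi^2/L_k$, and the negative indices contribute the same amount. This proves \eqref{slow}.

Let $P=W^*(N)=\bigotimes_{i\in\Z}M$ and let
\[\mathcal B=\bigotimes_{i\in\Z}z_iBz_i^*.\]
By \thmref{main}, this is an infinite tensor product of Cartan subalgebras, hence a Cartan subalgebra of $P$. By \eqref{conj}, its factor of index $i$ is $B_{\cC_k}$ when $|i|\in I_k$.

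Since $g_k$ preserves $\cC_k$, it normalizes $B_{\cC_k}$. Hence $b$ normalizes $\mathcal B$. By \eqref{slow}, the partial products of $z=\bigotimes_iz_iz_{i-1}^*$ form a Cauchy sequence for $\|\cdot\|_2$, so they converge to a unitary $z\in P$. The factor of index $i$ of $a\mathcal Ba^{-1}$ is $z_{i-1}Bz_{i-1}^*$. Therefore $za$ normalizes $\mathcal B$. Thus the normalizer of $\mathcal B$ generates an algebra which contains $P$, $b$ and $a$. This algebra is $W^*(G)$.

It remains to show that the relative commutant of $\mathcal B$ in $W^*(G)$ is contained in $P$. For $i\in I_k$ and $v\in\cC_k$, let $s_{i,v}\in N$ be the flip $\sigma_v$ placed at the coordinate $i$. It belongs to $\mathcal B$. The Fourier coefficients of an element commuting with $\mathcal B$ are square summable and invariant under conjugation by the $s_{i,v}$. So it suffices to show that each $\gamma\in G\setminus N$ has infinitely many distinct commutators $s_{i,v}\gamma s_{i,v}^{-1}\gamma^{-1}$. If $\gamma$ has image $m\ne0$ in $\Z$, the support of this commutator is $\{i,i+m\}$, and we let $i$ tend to infinity. If $\gamma\in G_0$, we take $j$ and $m$ as in \eqref{tail} and $i=4^k+j$, which lies in $I_k$ for large $k$. We choose $v\in\cC_k$ moved by $g_k^m$. The support of the commutator is then $\{i\}$, and we let $k$ tend to infinity.

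Thus $\mathcal B$ is maximal abelian in $W^*(G)$, and it is a Cartan subalgebra. The centre of $W^*(G)$ is contained in the factor $P$, so it is trivial.
\end{proof}

\begin{rem}
The flips are essential in \lemref{hadamard}. I do not know whether the W*-algebras of Thompson's groups $F$ and $T$, which do not contain $H$, have Cartan subalgebras.
\end{rem}

\end{document}
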